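\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{enumitem,booktabs,amsthm,amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defintro}[thmintro]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\lie}{\mathfrak}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\numberwithin{equation}{section}

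\title[Irreducible Laplacian eigenspaces]{Irreducibility of the Laplacian eigenspaces of spherical spaces, normal homogeneous spaces and Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the compact homogeneous spaces $G/K$ that carry an invariant metric whose real Laplacian eigenspaces are all irreducible under $G$. Among the irreducible symmetric spaces, these are known to be the ones of rank one.

We prove that a spherical space carries such a metric exactly when its little Weyl group is abelian, and we characterize all pairs $(G,K)$ for which the metric can be chosen normal. We also show that a generic left-invariant metric on any compact connected Lie group has irreducible eigenspaces, which answers a question of Guillemin.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The Laplacian $\Delta_g$ of a closed connected Riemannian manifold $(M,g)$ has discrete spectrum and finite-dimensional eigenspaces. By a theorem of Uhlenbeck \cite{Uhl}, in dimension at least two the eigenspaces of a generic metric are lines. A group of isometries acts on every eigenspace, so in the presence of symmetries the most one can ask is that these representations be irreducible.

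\begin{defintro}
A metric $g$ invariant under a compact group $G$ is \emph{$G$-simple} if every eigenspace of $\Delta_g$ in $C^\infty(M,\R)$ is an irreducible real $G$-module.
\end{defintro}

Morozov and Shelukhin \cite{MS} recently extended Uhlenbeck's theorem, in this sense, to finite groups. We consider the opposite situation, in which $G$ is a compact connected Lie group and $M=G/K$ is homogeneous, with isotropy representation $\lie m$. The invariant metrics then depend on finitely many parameters, and $G$-simple ones need not exist.

Berger, Gauduchon and Mazet \cite[Prop.~C.I.8]{BGM} showed that $M$ is $G$-simple if the identity component of $K$ is transitive on the unit sphere of $\lie m$. Petrecca and R\"oser \cite{PR} proved that an irreducible symmetric space is $G$-simple only in rank one; see also \cite{OM} for the eigenspaces in higher rank. Lauret and Rossi Bertone \cite{LRB} extended this to simply connected strongly isotropy irreducible spaces, where the only further examples are $\mathrm G_2/\SU(3)$ and $\Spin(7)/\mathrm G_2$. They show that two linearly independent spherical weights prevent the standard metric from being $G$-simple, and they find such weights case by case.

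Our first result settles the existence problem, among all invariant metrics, for every \emph{spherical pair}, that is, whenever $L^2(G/K)$ is multiplicity free. The spherical weights of such a pair span a vector space on which a finite reflection group acts, the \emph{little Weyl group}. For a symmetric space this is the Weyl group of the restricted root system.

\begin{thmintro}[see Thm.~\ref{thm:main}]\label{intro:sph}
For a spherical pair $(G,K)$ the following are equivalent: some invariant metric is $G$-simple; a generic invariant metric is $G$-simple; the little Weyl group is abelian; the algebra $\C[\lie m]^K$ is generated in degree at most two. If these conditions fail, then for every invariant metric the number of irreducible summands of the eigenspaces is unbounded.
\end{thmintro}

An irreducible real reflection group is abelian only in rank one, so this contains the theorem of Petrecca and R\"oser. It also covers their results on Hopf fibrations and on products of rank-one symmetric spaces. For $G$ simple and $K$ connected we list the spaces that occur and determine exactly which of their metrics are $G$-simple.

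For normal metrics, that is, those induced by bi-invariant metrics on $G$, no assumption on the pair is needed. Let $\lie g=\lie z\oplus\lie g_1\oplus\dots\oplus\lie g_n$ be the splitting into the center and the simple ideals, and write $X=X_{\lie z}+X_1+\dots+X_n$ for $X\in\lie m=\lie k^\perp$.

\begin{thmintro}[see Thms.~\ref{thm:normal} and \ref{thm:standard}]\label{intro:normal}
A space $G/K$ has a $G$-simple normal metric if, and only if, $\C[\lie m]^K$ is generated by the linear functions of $X_{\lie z}$ and by $|X_1|^2,\dots,|X_n|^2$.

In dimension at least two, a standard homogeneous space or an isotropy irreducible space is $G$-simple if, and only if, $K$ is transitive on the unit sphere of $\lie m$.
\end{thmintro}

The second statement is the converse of the theorem of Berger, Gauduchon and Mazet for these spaces. Whether it holds in the isotropy irreducible case was left open in \cite{PR}. Here $K$ may be disconnected, so the spaces of Wang and Ziller \cite{WZ} are included.

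The basic non-spherical case is that of a trivial subgroup $K$. Guillemin asked whether a compact Lie group always has a $G$-simple left-invariant metric. Schueth \cite{Sch}, who records the question, proved this for the groups $\SU(2)\times\dots\times\SU(2)\times T$, with $T$ a torus, and for their quotients by discrete central subgroups. We answer it for all connected groups.

\begin{thmintro}[see Thm.~\ref{thm:exist}]\label{intro:group}
On every compact connected Lie group $G$, a generic left-invariant metric is $G$-simple. More generally, a generic invariant metric on $G/K$ is $G$-simple if the algebra of invariant differential operators is generated by vector fields and central elements of order at most two.
\end{thmintro}

None of these three theorems relies on a classification. The main external tool for Theorems \ref{intro:sph} and \ref{intro:normal} is Knop's Harish-Chandra isomorphism \cite{Knop}. Theorem \ref{intro:group} comes from a study of the irreducible factors of the characteristic polynomials introduced by Schueth. We do not obtain a criterion for all pairs and all invariant metrics at once. For instance, on the full flag manifold of a simple group of rank at least two we only exclude the normal metrics.

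Section \ref{sec:lapl} collects the background on invariant operators and real eigenspaces. Spherical pairs are treated in Section \ref{sec:sph} and normal metrics in Section \ref{sec:normal}. Section \ref{sec:groups}, which depends only on Section \ref{sec:lapl}, contains the proof of Theorem \ref{intro:group}.

\section{Laplacians and invariant differential operators}\label{sec:lapl}

\subsection{Preliminaries and notations}
Throughout, $G$ is a compact connected Lie group, $K\neq G$ is a closed subgroup and $M=G/K$. We fix an $\Ad(G)$-invariant inner product on $\lie g$ and split orthogonally
\[
\lie g=\lie k\oplus\lie m,\qquad \lie m=\lie m_0\oplus\lie m_1,\qquad \lie m_0=\lie m^K.
\]
The space $\lie m_0$ is a subalgebra of $\lie g$. It is the Lie algebra of $N_G(K)/K$, and its elements are the invariant vector fields on $M$.

Let $\widehat G_K$ be the set of classes of irreducible complex $G$-modules $V$ with $V^K\ne0$. By the Peter--Weyl theorem, $L^2(M,\C)$ is the Hilbert sum of the spaces $V^*\otimes V^K$ for $V\in\widehat G_K$. The pair is spherical when all these $V^K$ are lines.

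Let $\cD$ be the algebra of $G$-invariant differential operators on $M$ with complex coefficients. It is a quotient of $U(\lie g^\C)^K$ and acts on $V^*\otimes V^K$ through the second factor. The principal symbol identifies its associated graded algebra with $\C[\lie m]^K$; see \cite[Ch.~II, \S4]{Hel}. In particular, operators whose symbols generate $\C[\lie m]^K$ generate $\cD$.

\begin{lemma}\label{lem:modules}
The $\cD$-modules $V^K$, $V\in\widehat G_K$, are irreducible and pairwise inequivalent. In particular, $(G,K)$ is spherical if, and only if, $\cD$ is commutative.
\end{lemma}

\begin{proof}
This is standard. For $V\not\cong V'$, the map $U(\lie g^\C)\to\End V\oplus\End V'$ is onto by the density theorem, and averaging over $K$ shows that it remains onto on $K$-invariants.
\end{proof}

For $s=\sum s_{ij}Y_i\otimes Y_j\in\Sym^2(\lie m)^K$ put $\Delta_s=-\sum s_{ij}Y_iY_j$, and let $\cL\subset\cD$ be the real vector space of these operators. The Laplacians of the invariant metrics are the $\Delta_s$ with $s$ positive definite, so they form an open cone in $\cL$. The operators of order at most two form the space
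\begin{equation}\label{eq:D2}
\C\oplus\lie m_0^\C\oplus\cL^\C .
\end{equation}
The elements of $\lie m_0$ are real and skew-adjoint, while those of $\cL$ are real and self-adjoint. Hence passing from $V$ to $V^*\cong\overline V$ changes the sign of the eigenvalues of the former and preserves those of the latter.

\subsection{Real eigenspaces}
An irreducible module is of \emph{real} or \emph{quaternionic type} if it has an equivariant conjugate-linear map $J$ with $J^2=1$ or $J^2=-1$, respectively. Otherwise it is not self-dual and is of \emph{complex type}. In the quaternionic case, the eigenvalues of an element of $\cL$ on $V^K$ have even multiplicity.

\begin{prop}[{\cite[Sec.~3]{Sch}, \cite[Sec.~1]{PR}}]\label{prop:crit}
An invariant metric with Laplacian $\Delta$ is $G$-simple if, and only if, the following hold for all $V,V'\in\widehat G_K$.
\begin{enumerate}[label=\textup{(S\arabic*)}]
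\item\label{S1} If $V'\not\cong V,V^*$, then $\Delta$ has no common eigenvalue on $V^K$ and $V'^K$.
\item\label{S2} The eigenvalues of $\Delta$ on $V^K$ are simple if $V$ is of real or complex type, and double if $V$ is of quaternionic type.
\end{enumerate}
\end{prop}

By \emph{generic} we mean outside a countable union of proper algebraic subsets, so that generic elements form a residual set of full measure. For fixed $V$ and $V'$, each of the two conditions fails on an algebraic subset of $\cL$, defined by the existence of a common, double or triple root of characteristic polynomials. Thus, as in \cite{Sch,PR}, a generic element of a subspace $\cL'\subset\cL$ satisfies all the conditions as soon as each single one is satisfied by some element of $\cL'$.

\begin{lemma}\label{lem:comm}
Suppose that $\cD$ is commutative and generated by subspaces $\lie v\subset\lie m_0$ and $\cL'\subset\cL$, with $Z^2\in\cL'$ for all $Z\in\lie v$. Then a generic element of $\cL'$ satisfies \ref{S1} and \ref{S2}.
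\end{lemma}

\begin{proof}
All $V^K$ are lines, so the quaternionic type does not occur and \ref{S2} holds. Suppose that every element of $\cL'$ acts by the same scalar on $V^K$ and $V'^K$. The two linear forms by which $\lie v$ acts have the same square, so they agree up to sign. After replacing $V'$ by its dual if necessary, all the generators of $\cD$ act by the same scalars. Then $V\cong V'$ by Lemma \ref{lem:modules}.
\end{proof}

\section{Spherical pairs}\label{sec:sph}

In this section $(G,K)$ is a spherical pair.

\subsection{The little Weyl group}
Let $\Gamma$ be the set of highest weights of the irreducible submodules of $C^\infty(M,\C)$. It is a finitely generated monoid, being the weight monoid of the affine spherical variety $G^\C/K^\C$; see \cite{VK,Tim}. Let $\Lambda$ be the lattice it generates and $\lie a^*$ its real span. The \emph{rank} of the pair is $r=\dim\lie a^*$. The set $\Gamma$ is Zariski dense in $\lie a^*$, and rationality in $\lie a^*$ always refers to $\Lambda$. Let $\delta$ be the half-sum of the positive roots of $G$. Applied to $G^\C/K^\C$, Knop's theorem reads as follows.

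\begin{thm}[Knop \cite{Knop}]\label{thm:knop}
There are a subgroup $W_M$ of the Weyl group of $G$, which preserves $\delta+\lie a^*$ and acts faithfully on it as a reflection group, and an algebra isomorphism $\cD\to\C[\delta+\lie a^*]^{W_M}$ with the following property. An operator acts on the submodule of highest weight $\lambda\in\Gamma$ by the value of the corresponding polynomial at $\delta+\lambda$.
\end{thm}

Choose an inner product on the span of the weight lattice of $G$ that is Weyl invariant and rational on that lattice. The orthogonal projection $\bar\delta$ of $\delta$ to $\lie a^*$ is rational, and the projection $\delta+\lie a^*\to\lie a^*$ is $W_M$-equivariant. We can therefore write Knop's isomorphism as
\[
\cD\to\C[\lie a^*]^{W_M},\qquad D\mapsto\chi_D,
\]
where the eigenvalue of $D$ at $\lambda$ is $\chi_D(\bar\delta+\lambda)$. The duality $\lambda\mapsto\lambda^*=-w_0\lambda$, with $w_0$ the longest element of the Weyl group of $G$, is a linear isometry that preserves $\Gamma$ and $\delta$. Hence it fixes $\bar\delta$.

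\begin{lemma}\label{lem:degree}
The order of $D$ is the degree of $\chi_D$, so that $\C[\lie m]^K\cong\C[\lie a^*]^{W_M}$ as graded algebras. For $Z\in\lie m_0$, the polynomial $\chi_Z$ is a linear form. For $D\in\cL$, we have $\chi_D=Q_D-Q_D(\bar\delta)$ with $Q_D$ a real $W_M$-invariant quadratic form.
\end{lemma}

\begin{proof}
A differential operator has order at most $m$ exactly when it is bounded from the Sobolev space $H^m$ to $L^2$. We compute the Sobolev norm with a normal metric, whose eigenvalues grow like $|\lambda|^2$. Boundedness then means that $\chi_D(\bar\delta+\lambda)=O((1+|\lambda|)^m)$ on $\Gamma$. Restricting to the multiples of each $\lambda\in\Gamma$ and using Zariski density, we see that this is equivalent to $\deg\chi_D\le m$.

By the remark after \eqref{eq:D2}, we have $\chi_Z(x^*)=-\chi_Z(x)$ for $Z\in\lie m_0$ and $\chi_D(x^*)=\chi_D(x)$ for $D\in\cL$. So $\chi_Z$ has no constant term. By the first assertion the $\chi_Z$ span the $W_M$-invariant linear forms, which are therefore all odd under duality. For $D\in\cL$, the linear part of $\chi_D$ is thus both even and odd, and it vanishes. The constant term is determined by $D1=0$.
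\end{proof}

Split $\lie a^*=\lie a_0\oplus\lie a_1\oplus\dots\oplus\lie a_k$ into the fixed space $\lie a_0$ and the irreducible components of the reflection group $W_M$. For $i\ge1$, the $\lie a_i$ are absolutely irreducible and pairwise inequivalent. They are rational, since they are spanned by $(-1)$-eigenlines of rational reflections. The invariant quadratic forms are
\begin{equation}\label{eq:Q}
Q(x)=Q_0(x_0)+c_1|x_1|^2+\dots+c_k|x_k|^2,
\end{equation}
with $Q_0$ an arbitrary form on $\lie a_0$. Comparing degrees one and two in Lemma \ref{lem:degree} gives $\dim\lie m_0=\dim\lie a_0$ and $\dim\Sym^2(\lie m_1)^K=k$. Hence
\begin{equation}\label{eq:d}
d:=\dim\lie m_0+\dim\Sym^2(\lie m_1)^K=\dim\lie a_0+k\le r .
\end{equation}

\subsection{Repetitions of eigenvalues}
For the single quadratic form of the standard metric, repetitions were found in \cite{PR} and \cite{LRB}. We need them for several forms simultaneously.

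\begin{lemma}\label{lem:rep}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $A\neq0$ be a rational endomorphism of $\lie a^*$. There are arbitrarily large finite subsets of $\bar\delta+\Gamma$ on which every quadratic form that makes $A$ skew-symmetric is constant.
\item Consider fewer than $r$ rational forms on $\lie a^*$, each linear or quadratic. There are $\lambda,\mu\in\Gamma$, with $\mu\ne\lambda,\lambda^*$, such that each form has the same value at $\bar\delta+\lambda$ and $\bar\delta+\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma_1,\dots,\gamma_m$ generate $\Gamma$, and let $C$ be the interior of the cone they span. A point of $C\cap\Lambda$ is the sum of an element of $\Gamma$ and one of the finitely many lattice points of $\sum_i[0,1]\gamma_i$. Hence $\gamma+(C\cap\Lambda)\subset\Gamma$ for some $\gamma\in\Gamma$. It follows that a sequence $x_n\in\bar\delta+\Lambda$ eventually lies in $\bar\delta+\Gamma$ if $x_n/t_n$ converges to a point of $C$ for some $t_n\to+\infty$.

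Below, $y$ belongs to the Zariski dense set $C\cap(\bar\delta+\Lambda)$, and $n$ tends to infinity through the integers with $(n-1)\bar\delta\in\Lambda$.

(i) Rescale $A$ so that it maps $\Lambda$ and $\bar\delta$ into $\Lambda$. Then $n\pm A$ preserve $\bar\delta+\Lambda$. Fix $N\geq1$, choose $y$ with $Ay\ne0$, and for $0\le j\le N$ put
\[
y_j=(n+A)^j(n-A)^{N-j}y=n^Ny+(2j-N)n^{N-1}Ay+O(n^{N-2}).
\]
For large $n$ these are $N+1$ distinct points of $\bar\delta+\Gamma$. If $A$ is skew-symmetric for $Q$, then $Q(nv+Av)=Q(nv-Av)$ for all $v$, and so $Q(y_{j+1})=Q(y_j)$.

(ii) Choose $y$ with $y^*\ne y$, unless duality is the identity on $\lie a^*$. The differentials at $y$ of the given forms are rational and fewer than $r$, so they all vanish on some $u\in\Lambda\setminus\{0\}$. Each form then has the same value at the distinct points $ny+u$ and $ny-u$. For large $n$ both lie in $\bar\delta+\Gamma$, and by the choice of $y$ they are not dual to each other.
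\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
For a spherical pair $(G,K)$ the following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Some invariant metric is $G$-simple.
\item A generic invariant metric is $G$-simple.
\item The group $W_M$ is abelian.
\item The algebra $\C[\lie m]^K$ is generated in degree at most two.
\item The rank equals $\dim\lie m_0+\dim\Sym^2(\lie m_1)^K$.
\end{enumerate}
If they fail, then for every $N$ there are $N$ inequivalent irreducible submodules of $C^\infty(M,\R)$ which, for each invariant metric, lie in a single eigenspace.
\end{thm}

\begin{proof}
Both (c) and (e) say that $\dim\lie a_i=1$ for all $i\ge1$. In that case $W_M$ consists of the sign changes of $x_1,\dots,x_k$, and (d) follows from Lemma \ref{lem:degree}. Conversely, by \eqref{eq:Q} the invariants of degree at most two lie in a subalgebra with $d$ generators, while $\C[\lie a^*]^{W_M}$ has transcendence degree $r$. So (d) implies (e).

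If (d) holds, then $\cD$ is generated by $\lie m_0$ and $\cL$, and Lemma \ref{lem:comm} gives (b). Clearly (b) implies (a).

Suppose now that $\dim\lie a_i\ge2$ for some $i\ge1$. Take independent rational vectors $u,w\in\lie a_i$ and set $Av=(v,u)w-(v,w)u$. This map is skew-symmetric for all the forms \eqref{eq:Q}. By Lemmas \ref{lem:degree} and \ref{lem:rep}(i), there are $2N$ weights in $\Gamma$ on which each element of $\cL$ has a single eigenvalue. They give at least $N$ inequivalent real submodules. This proves the last assertion and shows that (a) fails.
\end{proof}

In many cases the word ``generic'' can be replaced by an exact condition.

\begin{prop}\label{prop:exact}
The spectrum of a $G$-simple metric on a spherical space of rank $r$ spans a $\Q$-vector space of dimension at least $r$. If $\dim\lie m_0\le1$, then every invariant metric with this property is $G$-simple.
\end{prop}

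\begin{proof}
Write $Q_{\Delta_g}=\sum_{i=1}^p\theta_iR_i$, with linearly independent rational quadratic forms $R_i$ and real numbers $\theta_i$ independent over $\Q$. By Zariski density, the vectors $(R_i(\bar\delta+\lambda)-R_i(\bar\delta))_i$, $\lambda\in\Gamma$, span $\Q^p$. So the span of the spectrum has dimension $p$. If $p<r$, then \ref{S1} fails by Lemma \ref{lem:rep}(ii).

If $\dim\lie m_0\le1$, then \eqref{eq:Q} is a combination of the $d$ non-zero rational forms $|x_i|^2$. When $p\ge r$, we must have $d=r$, and the coefficients are independent over $\Q$. Two weights with the same eigenvalue for $g$ then have the same eigenvalue for every invariant metric. By Theorem \ref{thm:main} they are equal or dual.
\end{proof}

\subsection{Spherical pairs with simple $G$}
For $G$ simple and $K$ connected, the spherical pairs and their weights were determined by Kr\"amer \cite{Kra}. The symmetric pairs have $d=1$. Table \ref{tab:kraemer} lists the others up to local isomorphism, with the rank taken from Kr\"amer's table and $d$ read off from the isotropy representation.

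\begin{table}[htbp]
\centering
\begin{tabular}{lllcc}
$G/K$ & Range & $\lie m$ & $r$ & $d$\\
\toprule
$\mathrm G_2/\SU(3)$ & & $\C^3$ & $1$ & $1$\\
$\Spin(7)/\mathrm G_2$ & & $\R^7$ & $1$ & $1$\\
$\SU(n+1)/\SU(n)$ & $n\ge2$ & $\R\oplus\C^n$ & $2$ & $2$\\
$\Sp(n+1)/\Sp(n)\Un(1)$ & $n\ge1$ & $\C\oplus\mathbb H^n$ & $2$ & $2$\\
$\Spin(9)/\Spin(7)$ & & $\R^7\oplus\R^8$ & $2$ & $2$\\
$\Spin(8)/\mathrm G_2$ & & $\R^7\oplus\R^7$ & $3$ & $3$\\
\midrule
$\SU(m+n)/\SU(m)\SU(n)$ & $2\le m<n$ & $\R\oplus\C^{mn}$ & $m+1$ & $2$\\
$\SU(2n+1)/\Sp(n)\Un(1)$ & $n\ge2$ & $\R^{2n^2-n-1}\oplus\mathbb H^n$ & $2n-1$ & $2$\\
$\SU(2n+1)/\Sp(n)$ & $n\ge2$ & $\R\oplus\R^{2n^2-n-1}\oplus\mathbb H^n$ & $2n$ & $3$\\
$\SO(2n+1)/\Un(n)$ & $n\ge3$ & $\C^n\oplus\bigwedge^2\C^n$ & $n$ & $2$\\
$\SO(4n+2)/\SU(2n+1)$ & $n\ge2$ & $\R\oplus\bigwedge^2\C^{2n+1}$ & $n+1$ & $2$\\
$\SO(10)/\SO(2)\Spin(7)$ & & $\R^7\oplus\R^{16}$ & $4$ & $2$\\
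$\mathrm E_6/\Spin(10)$ & & $\R\oplus\C^{16}$ & $3$ & $2$\\
\bottomrule
\end{tabular}
\medskip
\caption{Non-symmetric spherical pairs with $G$ simple and $K$ connected, with the real irreducible summands of $\lie m$.}\label{tab:kraemer}
\end{table}

Since $\dim\lie m_0\le1$ in every case, Theorem \ref{thm:main} and Proposition \ref{prop:exact} give the following.

\begin{corol}
A spherical pair with $G$ simple and $K$ connected admits a $G$-simple metric if, and only if, it is locally isomorphic to a symmetric pair of rank one or to one of the first six entries of Table \ref{tab:kraemer}. Its $G$-simple metrics are the invariant metrics that have $r$ eigenvalues linearly independent over $\Q$.
\end{corol}

\section{Normal homogeneous spaces}\label{sec:normal}

We return to an arbitrary pair $(G,K)$, with $\lie g=\lie z\oplus\lie g_1\oplus\dots\oplus\lie g_n$ as in the Introduction.

\subsection{Arbitrary normal metrics}
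The Laplacian of a normal metric is the Casimir operator of the inducing inner product. It acts on the isotypical component of highest weight $\lambda$ by the scalar $(\lambda+2\delta,\lambda)$, computed in that inner product. Let $C_j\in\cL$ be the Casimir operator of $\lie g_j$ for the negative of its Killing form. Its symbol is a multiple of $|X_j|^2$. The normal Laplacians form an open cone in the span $\cL'$ of the $C_j$ and of the $Z^2$, $Z\in\lie z$.

\begin{lemma}\label{lem:nonsph}
If $(G,K)$ is not spherical, then for every normal metric the number of irreducible summands of the eigenspaces is unbounded.
\end{lemma}

\begin{proof}
We use a standard argument, cf.\ \cite{VK,Tim}. Let $u_1,u_2\in C^\infty(M,\C)$ be independent highest weight vectors of the same weight $\lambda$. The analytic functions on $M$ form an integral domain, and a binary form is a product of linear forms. So the highest weight vectors $u_1^ju_2^{N-j}$, $0\le j\le N$, are independent. The isotypical component of weight $N\lambda$ therefore has at least $N+1$ summands, and it lies in one complex eigenspace.
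\end{proof}

\begin{thm}\label{thm:normal}
The space $G/K$ has a $G$-simple normal metric if, and only if, $\C[\lie m]^K$ is generated by the linear functions of $X_{\lie z}$ and by $|X_1|^2,\dots,|X_n|^2$. In this case a generic normal metric is $G$-simple.
\end{thm}

\begin{proof}
If these functions generate, then $\cD$ is generated by $\lie z$ and the $C_j$. So $\cD$ is commutative, and Lemma \ref{lem:comm} applies to $\cL'$ and the image of $\lie z$ in $\lie m_0$.

Conversely, suppose that some normal metric is $G$-simple. The pair is spherical by Lemma \ref{lem:nonsph}, and in particular $\lie m_0$ is abelian. Let $a$ be the dimension of the image of $\lie z$ in $\lie m_0$. Let $E$ be the real span of the functions $|X_j|^2$ on $\lie m$, and put $b=\dim E$. This is also the dimension of the span of the $C_j$.

The eigenvalue of a normal metric at $\lambda\in\Gamma$ is determined by the values at $\bar\delta+\lambda$ of the forms $i\chi_Z$, $Z\in\lie z$, and $Q_{C_j}$. The former are rational for $Z$ in a suitable basis of $\lie z$, and the latter are rational because the Killing forms are. Lemma \ref{lem:rep}(ii) and \ref{S1} thus give
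\begin{equation}\label{eq:ab}
a+b\ge r .
\end{equation}

We claim that restriction to $\lie m_1$ is injective on $E$. Let $F=\sum_j c_j|X_j|^2$ vanish on $\lie m_1$. Consider an index $j$ such that some $Z\in\lie m_0$ has a component $Z_j\ne0$. As $Z_j$ is fixed by $K$, the non-zero space $\lie p=[Z_j,\lie g_j]$ is $K$-stable and orthogonal to $\lie k$. For $0\neq Y\in\lie p$ we have
\[
\langle[Y,[Z_j,Y]],Z_j\rangle=|[Z_j,Y]|^2\neq0,
\]
so $\lie p$ is not contained in the abelian algebra $\lie m_0$. Being $K$-stable, it contains a non-zero vector of $\lie m_1\cap\lie g_j$. Evaluating $F$ there gives $c_j=0$. It follows that $F$ vanishes on $\lie m_0$ too. A $K$-invariant form has no mixed terms between $\lie m_0$ and $\lie m_1$, so $F=0$ and the claim holds.

Hence $b\le\dim\Sym^2(\lie m_1)^K$, and clearly $a\le\dim\lie m_0$. By \eqref{eq:d} and \eqref{eq:ab}, both are equalities and $d=r$. So the linear invariants are the linear functions of $X_{\lie z}$, and their products together with $E$ span the quadratic invariants. By Theorem \ref{thm:main}, these generate $\C[\lie m]^K$.
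\end{proof}

\subsection{Standard and isotropy irreducible spaces}
Call a normal metric \emph{rational} if, up to a constant factor, it is induced by an inner product that is rational on the weight lattice. For semisimple $G$ the standard metric, given by the Killing form, is rational. For any $G$, the trace form of a faithful representation gives a rational metric. So every invariant metric on an isotropy irreducible space is rational.

\begin{thm}\label{thm:standard}
Let $\dim M\ge2$. A rational normal metric is $G$-simple if, and only if, $K$ is transitive on the unit sphere of $\lie m$. Otherwise the number of irreducible summands of its eigenspaces is unbounded.
\end{thm}

\begin{proof}
Invariant polynomials separate $K$-orbits, so transitivity means that $|X|^2$ generates $\C[\lie m]^K$. In this case the invariant metric is unique up to scale, and it is $G$-simple by \cite{BGM} or by Theorem \ref{thm:normal}.

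Conversely, suppose that the number of summands is bounded. The pair is spherical by Lemma \ref{lem:nonsph}. Up to scale, $Q_{\Delta_g}$ is a positive definite rational form. If $r\ge2$, it has a non-zero rational skew-symmetric endomorphism, and Lemma \ref{lem:rep}(i) gives a contradiction. So $r=1$. By Lemma \ref{lem:degree}, the algebra $\C[\lie m]^K$ then has a single generator, of degree one or two. Since $|X|^2$ is not the square of a linear form, it is such a generator.
\end{proof}

\begin{rem}
Under this condition $M$ is two-point homogeneous, hence isometric to a symmetric space of rank one \cite{Wang}. The unboundedness also lets us treat disconnected groups. Let $M$ be compact, connected and homogeneous, with $\dim M\geq 2$, and suppose that its full isometry group $I$ has irreducible isotropy. The metric comes from a trace form of $I$, so it is rational for the identity component $G$. An irreducible $I$-module has at most $[I:G]$ irreducible $G$-summands. So the eigenspaces are all irreducible under $I$ only if $M$ is symmetric of rank one.
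\end{rem}

\begin{example}
For $\SU(2)^3/\operatorname{diag}\SU(2)$ we have $\lie m=\{X_1+X_2+X_3=0\}\subset(\R^3)^3$. The invariants are generated by $|X_1|^2,|X_2|^2,|X_3|^2$. A generic normal metric is therefore $G$-simple, while the standard metric is not.
\end{example}

\section{Compact Lie groups and further non-spherical spaces}\label{sec:groups}

We let $S=\Sym^2(\lie g^\C)$ act on a $G$-module $V$ by $X\cdot Y\mapsto\frac12(XY+YX)$. Following Schueth \cite{Sch}, we consider
\[
p_V(t,s)=\det(t-s|_V),
\]
which we regard as a homogeneous polynomial on $\C\oplus S$. Its factors are homogeneous, and we always take them non-constant and monic in $t$. The connected group $G$ permutes the finitely many factors, so each of them is $\Ad(G)$-invariant. Our goal is the following.

\begin{thm}\label{thm:charpoly}
Let $V,V'$ be irreducible modules of a compact connected Lie group.
\begin{enumerate}[label=\textup{(\roman*)}]
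\item If $V'\not\cong V,V^*$, then $p_V$ and $p_{V'}$ are coprime.
\item If $V$ is of real or complex type, then $p_V$ is square-free. If $V$ is of quaternionic type, then $p_V$ is the square of a square-free polynomial.
\end{enumerate}
\end{thm}

\subsection{Two lemmas in rank one}
Let $e,h,f$ be the standard basis of $\lie{sl}_2(\C)$. Let $U$ be the irreducible module with weights $m,m-2,\dots,-m$ and weight lines $U_l$. The first lemma is Schueth's argument for $\SU(2)$ \cite[Thm.~4.1]{Sch}.

\begin{lemma}\label{lem:su2}
If $m$ is odd, the eigenvalues of $h^2$ on $U$ are double. If $m$ is even, those of $h^2+\varepsilon(e^2+f^2)$ are simple for small real $\varepsilon\ne0$.
\end{lemma}

\begin{proof}
The first claim is clear. For $m$ even, the operator splits into two blocks according to the weight modulo $4$. Each block is Hermitian and tridiagonal, with non-zero entries next to the diagonal, so its eigenvalues are simple. The spectra of the blocks are disjoint for $\varepsilon=0$, and hence for small $\varepsilon$.
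\end{proof}

\begin{lemma}\label{lem:irred}
The polynomial $F(t,a,b,c)=\det\bigl((t-ah^2-bh-c(e+f))|_U\bigr)$ is irreducible.
\end{lemma}

\begin{proof}
Suppose that $F=F_1F_2$. For $c=0$, the polynomial $F$ is the product of the forms $t-al^2-bl$ over the weights $l$. These forms are divided between $F_1$ and $F_2$, so two adjacent weights $j$ and $j+2$ belong to different factors. Substitute
\[
a=1,\qquad b=-2(j+1)+\beta,\qquad t=-j(j+2)+\tau .
\]
The diagonal entry at the weight $l$ becomes $\tau-l\beta-(l-j)(l-j-2)$. At $\tau=\beta=c=0$ it vanishes exactly for $l=j,j+2$. So $F_1$ and $F_2$ both vanish at this point. Moreover, the Taylor expansion of $F$ there begins with a non-zero multiple of the corresponding $2\times2$ minor,
\[
(\tau-j\beta)(\tau-(j+2)\beta)-\gamma c^2,\qquad \gamma=fe|_{U_j}\neq0 .
\]
This quadratic form has rank three, so it cannot be the product of the linear parts of $F_1$ and $F_2$.
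\end{proof}

\subsection{The factors of the characteristic polynomial}
Let $\lie t$ be the Lie algebra of a maximal torus and put $\lie h=\lie t^\C$. For each positive root $\alpha$, choose a standard triple $e_\alpha,h_\alpha,f_\alpha$ such that $f_\alpha$ is the adjoint of $e_\alpha$ in unitary representations. Put
\[
\lie r_\alpha=\lie h\oplus\C e_\alpha\oplus\C f_\alpha,\qquad \kappa_\alpha=e_\alpha\cdot f_\alpha\in S .
\]
An element $q\in\Sym^2\lie h$ is a quadratic form on $\lie h^*$ and acts on the weight space $V_\nu$ by $q(\nu)$. The function $q\mapsto q(\nu)$ determines $\nu$ up to sign.

We call an irreducible module $V$ \emph{elementary} if the image of $\lie g$ in $\End V$ is zero or isomorphic to $\lie{su}(2)$. Equivalently, its highest weight is zero or a multiple of the root of an ideal $\lie{su}(2)$ of $\lie g$.

The next proposition is the key step. The $\kappa_\alpha$ are, up to normalization, the operators of the Casimir connection \cite{MTL}. Following eigenvalues through the subalgebras $\lie r_\alpha$ was suggested by the construction of crystals in \cite{HKRW}. No result of these papers is needed.

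\begin{prop}\label{prop:key}
Let $V$ be irreducible and not elementary, with highest weight $\lambda$. Then the restriction to $\C\oplus\Sym^2\lie h$ of every factor $P$ of $p_V$ is divisible by $t-q(\lambda)$.
\end{prop}

\begin{proof}
Let $\Omega$ be the set of $\nu\in\lie h^*$ such that $t-q(\nu)$ divides $P(t,q)$. It is non-empty and stable under $-1$ and the Weyl group. Up to sign, its elements are weights of $V$. We must show that $\lambda\in\Omega$.

\emph{Step 1: $\Omega\neq\{0\}$.} The sum of the roots of $P(\cdot,s)$ is an $\Ad(G)$-invariant linear function of $s$. If $\Omega=\{0\}$, it vanishes at $X\cdot X$ for all $X\in\lie t$, hence for all $X\in\lie g$, and hence at a Casimir element. This is impossible, because a Casimir element acts on $V$ by a non-zero scalar.

We can therefore choose a dominant $\mu\in\Omega$ of maximal norm, and $\mu\ne0$. Let $R$ be the set of positive roots not proportional to $\mu$. For $c\in\C^R$ put $\kappa(c)=\sum_{\alpha\in R}c_\alpha\kappa_\alpha$. These operators preserve the weight spaces, so unique factorization gives
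\[
P(t,q+\kappa(c))=\prod_{\{\pm\nu\}\subset\Omega}P_\nu(t-q(\nu),c),
\]
where $P_\nu(t,c)$ is a factor of the characteristic polynomial of $\kappa(c)$ on $V_\nu+V_{-\nu}$. We also note that
\begin{equation}\label{eq:kappa}
\kappa_\alpha=\tfrac12\mu(h_\alpha)+f_\alpha e_\alpha\ \text{ on }V_\mu,\qquad
\kappa_\alpha=\tfrac12\mu(h_\alpha)+e_\alpha f_\alpha\ \text{ on }V_{-\mu}.
\end{equation}

\emph{Step 2: if $c$ is the coordinate vector of $\alpha\in R$, then every root $a$ of $P_\mu(\cdot,c)$ equals $\frac12\mu(h_\alpha)$.} By homogeneity, the linear form $t-q(\mu)-ax$ divides $P(t,q+x\kappa_\alpha)$. Hence it divides $\tilde P(t,q+x\kappa_\alpha)$ for some irreducible factor $\tilde P$ of the restriction of $P$ to $\C\oplus\Sym^2\lie r_\alpha$. In turn, $\tilde P$ divides the characteristic polynomial $p_U$ of an irreducible $\lie r_\alpha$-summand $U$ of $V$. Thus $U$ has a weight $\sigma\mu$, with $\sigma=\pm1$, on whose weight line $\kappa_\alpha$ acts by $a$.

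The space $\ker\alpha\subset\lie h$ is central in $\lie r_\alpha$. Since $\mu$ is not proportional to $\alpha$, some $z\in\ker\alpha$ acts on $U$ as the identity. The restriction of $p_U$ to the span of $h_\alpha\cdot h_\alpha$, $z\cdot h_\alpha$ and $z\cdot(e_\alpha+f_\alpha)$ is then the polynomial of Lemma \ref{lem:irred}. As $p_U$ is monic in $t$, it is irreducible too, and so $\tilde P=p_U$. Consequently every weight of $U$ lies in $\Omega$.

Since $\mu$ is dominant, we have $|\mu+\alpha|>|\mu|$. So $\sigma(\mu+\alpha)$ is not a weight of $U$, and \eqref{eq:kappa} gives $a=\frac12\mu(h_\alpha)$.

\emph{Step 3: $V$ or $V^*$ contains a vector $v\neq0$ of weight $\mu$ with $e_\alpha v=0$ for all $\alpha\in R$.} The mean of the roots of $P_\mu(\cdot,c)$ is a linear function of $c$. By Step 2, its value at $c=(1,\dots,1)$ is
\[
b=\tfrac12\sum_{\alpha\in R}\mu(h_\alpha).
\]
These roots are eigenvalues of the Hermitian operator $\sum_{\alpha\in R}\kappa_\alpha$ on $V_\mu\oplus V_{-\mu}$. By \eqref{eq:kappa}, this operator is bounded below by $b$. So $b$ is an eigenvalue, on $V_\mu$ or on $V_{-\mu}$. In the first case an eigenvector is killed by all $e_\alpha$, $\alpha\in R$. In the second case it is killed by all $f_\alpha$, $\alpha\in R$, and we take its conjugate in $\overline V\cong V^*$.

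\emph{Step 4: conclusion.} If $R$ contains all simple roots, then $v$ is a highest weight vector. So $\mu=\lambda$ or $\mu=-w_0\lambda$, and in both cases $\lambda\in\Omega$.

Otherwise the dominant weight $\mu$ is a positive multiple of a simple root $\alpha$. Then $\alpha$ is orthogonal to the other simple roots, so it is the root of an ideal $\lie{su}(2)$. For the complementary ideal, $v$ is a highest weight vector of weight zero. That ideal therefore kills $v$, and by irreducibility it acts trivially. This makes $V$ elementary, against the assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:charpoly}]
Let $\lambda,\lambda'$ be the highest weights of $V,V'$.

(i) Suppose that $p_V$ and $p_{V'}$ have a common factor. Then the Casimir element of each simple ideal acts on $V$ and $V'$ by the same scalar. If both modules are elementary, this gives $V\cong V'$.

Suppose instead that $V$, say, is not elementary. By Proposition \ref{prop:key}, one of $\pm\lambda$ is a weight of $V'$. So $V'$ is not elementary either, and one of $\pm\lambda'$ is a weight of $V$. Hence $|\lambda|=|\lambda'|$. The weights of maximal norm in $V'$ are Weyl conjugate to $\lambda'$, so $V'\cong V$ or $V'\cong V^*$.

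(ii) The exponents of the irreducible factors of $p_V$ are the multiplicities of the eigenvalues of a generic $s\in\Sym^2\lie g$. They are even in the quaternionic case. For elementary $V$ the claim now follows from Lemma \ref{lem:su2}, since $V$ is of real type for even $m$ and of quaternionic type for odd $m$.

Let $V$ be non-elementary. By Proposition \ref{prop:key}, the number of irreducible factors of $p_V$, counted with multiplicity, is at most $\dim(V_\lambda\oplus V_{-\lambda})$. This dimension is $2$ if $V$ is self-dual and $1$ otherwise. So $p_V$ is irreducible in the complex case, and it is the square of an irreducible polynomial in the quaternionic case.

In the real case it remains to find one element of $S$ with one simple eigenvalue. Take a principal triple $e,h,f$ in $\lie g^\C$, with $h\in\lie h$ and $\alpha(h)=2$ for all simple roots $\alpha$. The largest eigenvalue $m=\lambda(h)$ of $h$ is simple. Hence $V=U\oplus U'$ under this $\lie{sl}_2$, where $U$ is irreducible of dimension $m+1$ and all weights of $U'$ have absolute value less than $m$. The invariant symmetric bilinear form of $V$ is non-degenerate on the isotypical component $U$, so $m$ is even. By Lemma \ref{lem:su2}, for small real $\varepsilon\neq0$ the eigenvalues of $h^2+\varepsilon(e^2+f^2)$ on $V$ near $m^2$ are simple.
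\end{proof}

\subsection{Existence of $G$-simple metrics}

\begin{thm}\label{thm:exist}
Suppose that $\cD$ is generated by invariant vector fields and central elements of order at most two. Then a generic invariant metric on $G/K$ is $G$-simple. In particular, a generic left-invariant metric on a compact connected Lie group $G$ is $G$-simple.
\end{thm}

\begin{proof}
Let $\mathcal C$ be the intersection of $\cL$ with the center of $\cD$. The center is stable under complex conjugation and under the formal transpose, which acts on the summands of \eqref{eq:D2} by $1,-1,1$. So $\cD$ is generated by $\lie m_0$ and $\mathcal C$.

Let $L$ be the identity component of $N_G(K)/K$, whose Lie algebra is $\lie m_0$. By Lemma \ref{lem:modules}, the space $\mathcal C$ acts on each $V^K$ by scalars, and $V^K$ is an irreducible $L$-module. The same lemma shows that $V$ is determined by this $L$-module together with these scalars.

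The scalars are the same for $V$ and $V^*$. Hence $V$ is self-dual exactly when the $L$-module $V^K$ is. In that case the structure map $J$ restricts to $V^K$. So $V$ and $V^K$ always have the same type.

We now apply Theorem \ref{thm:charpoly} to $L$, noting that $\Delta_s\in\cL$ for $s\in\Sym^2\lie m_0$. By part (ii), the discriminant of $p_{V^K}$, or of its square root, is a non-zero polynomial. So some real $s$ satisfies \ref{S2} for $V$.

Next let $V'\not\cong V,V^*$. If an element of $\mathcal C$ acts by different scalars on $V^K$ and $V'^K$, then it satisfies \ref{S1} for this pair. Otherwise $V'^K$ is equivalent, as an $L$-module, to neither $V^K$ nor its dual. By part (i), the resultant of $p_{V^K}$ and $p_{V'^K}$ is non-zero, so some real $s$ satisfies \ref{S1}.

Each condition of Proposition \ref{prop:crit} is thus satisfied by some element of $\cL$, and a generic element satisfies them all. For trivial $K$ the hypothesis holds because $\cD=U(\lie g^\C)$.
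\end{proof}

\begin{example}
Suppose that $K$ is transitive on the unit sphere of $\lie m_1$. Then $\C[\lie m]^K$ is generated by the linear invariants and $|X|^2$, so $\cD$ is generated by $\lie m_0$ and a Casimir operator of $G$. Hence Theorem \ref{thm:exist} applies, for instance, to the non-spherical pair $S^{4n+3}=\Sp(n+1)/\Sp(n)$. Its hypothesis is also preserved by products. So it applies to every product of such spaces, compact connected Lie groups and spherical spaces with abelian little Weyl group.
\end{example}

\end{document}
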